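# Identities of algebras with an arbitrary Hopf action: finite bases, integral exponents, and the failure of representability

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $H$ be a Hopf algebra over a field of characteristic zero, acting on an associative PI algebra $W$ with finite-dimensional image in $\operatorname{End}W$. We prove that the $H$-identities of $W$ have a finite basis, and that the $H$-exponent of $W$ exists and is an integer. This solves the Specht problem for PI module algebras over every finite-dimensional Hopf algebra and proves the Amitsur–Bahturin conjecture. Involutions and superinvolutions may be added to the action. In contrast, we show that Kemer's representability theorem fails for every non-semisimple finite-dimensional Hopf algebra.

## 1. Introduction

Throughout, $F$ has characteristic zero, and algebras are associative but not necessarily unital. "PI" means satisfying a nonzero ordinary identity, and "affine" means finitely generated.

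### Previous results

Kemer [Ke] proved the *representability theorem*: an affine PI algebra has the same identities as a finite-dimensional algebra, and any PI algebra has the same identities as the Grassmann envelope of a finite-dimensional superalgebra. From it he deduced that every T-ideal is finitely generated, solving Specht's problem. Shchigolev [Sh] extended finite generation to T-spaces. Giambruno and Zaicev [GZ] used representability to prove Amitsur's conjecture that the codimensions have an integral exponent.

Kemer's theorems were extended to finite group gradings by Sviridova [S1] (abelian groups) and Aljadeff and Kanel-Belov [AK]. For involutions, the affine case is due to Sviridova [S2], and the general case to Sviridova [S3] and Aljadeff, Giambruno and Karasik [AGK]. Karasik [Ka] proved representability, the finite basis property and integrality of the exponent for **semisimple** finite-dimensional Hopf algebras.

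For other Hopf algebras the Jacobson radical need not be invariant, and the invariant Wedderburn–Malcev theorem fails. I know of no general finite basis or representability theorem in that setting. The *Amitsur–Bahturin conjecture* [Go, §1] asserts that the exponent exists and is an integer for every finite-dimensional module algebra over any Hopf algebra. Gordienko proved it when the radical is invariant, and for iterated Ore extensions of semisimple Hopf algebras by skew-primitive elements. He also reduced it to a property of $H$-simple algebras. See [Go] for these results.

### New results

Let $W$ be a module algebra over a Hopf algebra $H$, and let $\bar H$ be the image of $H$ in $\operatorname{End}W$. The antipode $S$ need not be bijective. An *extra symmetry* is an invertible operator $g$ normalizing $\bar H$ such that $g(xy)$ is a fixed linear combination of terms $(hgx)(h'gy)$ and $(h'gy)(hgx)$, with $h,h'\in\bar H$.

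An **admissible action** is a finite-dimensional algebra $\mathcal H\subseteq\operatorname{End}W$ generated by $\bar H$ and a possibly empty set of extra symmetries. Examples are:

- any action of a finite-dimensional Hopf algebra;
- any Hopf action on a finite-dimensional algebra, including Lie algebra actions by derivations;
- involutions, superinvolutions, and finite groups of automorphisms and anti-automorphisms.

We regard the elements of $\mathcal H$ as unary operations. Identities, varieties and endomorphisms refer to this signature. A *T-space* is a subspace of a relatively free algebra stable under all endomorphisms. The *codimension* $c_n(W)$ is the dimension of the space of maps $W^n\to W$ spanned by all $h_1(x_{\sigma(1)})\cdots h_n(x_{\sigma(n)})$, with $h_i\in\mathcal H$ and $\sigma\in\mathfrak S_n$.

**Theorem A.** *Let $W$ be a PI algebra with an admissible action. Its identities have a finite basis. Moreover, its relatively free algebra of countable rank satisfies the ascending chain condition (ACC) on T-spaces.*

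**Theorem B.** *Let $W$ be a non-nilpotent PI algebra with an admissible action. There are integers $\alpha\ge1$ and $r$ such that*
$$n^{-r}\alpha^n\le c_n(W)\le n^{r}\alpha^n\qquad\text{for all large }n.$$
*In particular, the Amitsur–Bahturin conjecture holds.*

**Theorem C.** *For every non-semisimple finite-dimensional Hopf algebra $H$ there is an affine PI $H$-module algebra whose identities differ from those of every finite-dimensional $H$-module algebra, and from those of every Grassmann envelope of a finite-dimensional $H$-module superalgebra, over every extension field.*

Together with [Ka], Theorem C shows that representability holds for a finite-dimensional Hopf algebra if and only if it is semisimple. Theorems A and B therefore cannot be proved by the usual route. We instead prove a Noetherian property for modules over a Lie algebra of derivations. For the trivial action this gives a new proof of Kemer's finite basis theorem.

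Several tools are borrowed. The induction on alternating sets is Kemer's. The trace operators and Cayley–Hamilton identity of §4 follow Razmyslov and Zubrilin (see [KKR]). Artin–Rees arguments entered the subject through Grishin and Belov. The link with Lie algebras of vector fields appears in the commutative case in [FKK]. Determinants of trace forms were used to construct multialternating polynomials by Razmyslov, by Giambruno, Shestakov and Zaicev, and by Gordienko.

## 2. Preliminaries

Codimensions and strict inclusions of T-spaces survive extension of scalars. In §§2–7 we may therefore assume that $F$ is algebraically closed. We use the following published results.

**(P1)** (Shirshov; see [KKR].) An affine PI algebra is spanned by products of boundedly many powers of words from a fixed finite set of words in the generators. In particular, it has polynomial growth.

**(P2)** ([KKR], [MR, Ch. 13], [D, §3.3].) An affine PI algebra satisfies a Capelli identity and ACC on prime ideals. Some finite product of its minimal primes, with repetitions, is zero. Its minimal primes are stable under derivations.

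**(P3)** ([MR, §§13.6, 13.9].) Let $E'$ be a prime affine PI algebra. Every nonzero ideal of $E'$ contains a nonzero central element. The commutative algebra $T$ generated by the reduced traces of elements of $E'$ is affine, and $E'T$ has a nonzero ideal contained in $E'$.

**(P4)** ([Sk], [SV]; see [Go, §2] for the nonunital case.) For any Hopf algebra $H$, a finite-dimensional $H$-module algebra without nonzero nilpotent $H$-ideals is unital, self-injective, and a direct product of $H$-simple algebras.

**(P5)** (See [GGOW, Theorem 1.4].) Let $\mathcal B$ be a linear space of bilinear forms on an $\alpha$-dimensional space over an algebraically closed field. Suppose $\dim U+\dim U'\le\alpha$ whenever $\mathcal B(U,U')=0$. Then for some $k$ there are $\beta_{pq}\in\mathcal B$, $1\le p,q\le k$, whose Gram matrices form an invertible $k\alpha\times k\alpha$ block matrix.

Every $h$ in an admissible $\mathcal H$ satisfies a *product rule*: $h(xy)$ is a fixed linear combination of terms $h'(x)h''(y)$ and $h''(y)h'(x)$. Indeed, the operators with this property form a subalgebra.

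**Lemma 1.** *Let $B$ be finite-dimensional with an admissible action and no nonzero nilpotent $\mathcal H$-ideal. Then $B$ has no nonzero nilpotent $H$-ideal, and it is a product of unital $\mathcal H$-simple algebras.*

*Proof.* Let $g$ be an extra symmetry and let $I,I'$ be $H$-ideals. The rule for $g(xy)$ shows that $g^{-1}I$ is an $H$-ideal and that $(g^{-1}I)(g^{-1}I')\subseteq g^{-1}(II'+I'I)$. So the largest nilpotent $H$-ideal is $\mathcal H$-stable, hence zero. Apply (P4). The extra symmetries permute the $H$-simple factors, and the sums over orbits are $\mathcal H$-simple. ∎

### Reduction to an affine algebra

Let $\mathcal V$ be a variety of algebras with $\mathcal H$-action satisfying an ordinary identity and all multilinear identities of $W$ of degree at most two. Its members inherit admissible actions. Let $O(n)$ be the multilinear part of degree $n$ of its relatively free algebra.

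By the Amitsur–Regev theorem [GZ, Ch. 4], the ordinary cocharacters lie in some hook $\lambda_{k+1}\le k$. The free $\mathcal V$-algebra on a space $V$ is a $GL(V)$-quotient of an ordinary relatively free PI algebra on $\mathcal H\otimes V$. By the Littlewood–Richardson rule, all constituents of $O(n)$ therefore satisfy $\lambda_{d+1}\le d$, where $d=k\dim\mathcal H$.

Take the superspace $V=F^{d|d}$ and form the free $\mathcal V$-superalgebra
$$A=\bigoplus_{n\ge1}O(n)\otimes_{\mathfrak S_n}V^{\otimes n}.$$
It is affine by the product rule. Its even part is PI, so $A$ is PI [BC]. Let $\mathcal H'$ be generated by the operators from $\mathcal H$ and the parity operator. This is an admissible action on $A$, with Hopf algebra $H'=H\otimes F[\mathbb Z/2]$. As an $\mathcal H'$-algebra, $A$ is relatively free on $z_1,\dots,z_d$, where $z_i$ is the sum of the $i$th even and $i$th odd basis vectors.

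Each $f\in O(n)$ defines a map $f^\pm:A^n\to A$ by evaluation with Koszul signs. For a T-space $\Gamma$ with multilinear parts $\Gamma(n)$, the values of the maps $f^\pm$, $f\in\Gamma(n)$, span
$$\Gamma(A)=\bigoplus_n\Gamma(n)\otimes_{\mathfrak S_n}V^{\otimes n}.$$
Every irreducible $\mathfrak S_n$-module with $\lambda_{d+1}\le d$ occurs in $V^{\otimes n}$ [BR]. Hence
$$f\mapsto f^\pm\text{ is injective, and }\Gamma\mapsto\Gamma(A)\text{ preserves strict inclusions.}\tag{1}$$

In §§3–5 we treat $A$ simply as an $\mathcal H'$-algebra, and signs play no role.

## 3. Three Noetherian lemmas

Let $E\subseteq\operatorname{End}A$ be generated by $\mathcal H'$ and the left and right multiplications $L_a,R_a$. It is an affine graded algebra. Write $E_+$ for its part of positive degree.

For $\xi\in A^d$, let $D_\xi$ be the derivation commuting with $\mathcal H'$ that sends $z_i$ to $\xi_i$. For $z=(z_1,\dots,z_d)$, $D_z$ is the Euler derivation. Put
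$$\mathfrak g=Fz\oplus(A_{\ge2})^d.$$
Under componentwise action, $E_+\mathfrak g\subseteq\mathfrak g$, and $D_\eta\mathfrak g\subseteq\mathfrak g$ for $\eta\in\mathfrak g$. We identify $\mathfrak g$ with a Lie algebra of derivations. It normalizes $E$ and $E_+$. All our $\mathfrak g$-modules are nonnegatively graded, with $D_z$ acting by the degree.

Call $M$ **$\mathfrak g$-Noetherian** if, for every affine commutative unital algebra $R$, the $\mathfrak g$-stable $R$-submodules of $M_R=R\otimes M$ satisfy ACC. Here $\mathfrak g$ acts trivially on $R$. When further operators are listed, as in "$(\mathfrak g,E_+)$-Noetherian", we consider only submodules also stable under them. These properties pass to subquotients and extensions.

A *monomial map* $A^k\to A^{\otimes n}$ has the form $w_1\otimes\dots\otimes w_n$, where the $w_j$ are nonempty words in letters $h(x_i)$, $h\in\mathcal H'$, and each variable occurs exactly once in total. *Polynomial maps* are linear combinations of monomial maps. They commute with $\mathfrak g$ and, by the product rule, are closed under composition. Fixing some arguments and taking linear combinations gives polynomial maps *with constants*.

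Fix $n$ and a finite set of distinguished variables. In a monomial, replace each maximal subword free of these variables by one new variable. If the operators on the distinguished variables come from a fixed basis of $\mathcal H'$, only finitely many monomials result. We call them *patterns*.

For a $\mathfrak g$-quotient $P$ of $A^{\otimes n}$, let $P^{[m]}$ be the space of polynomial maps with constants $A^m\to P$. Extend this notation to finite direct sums. The Lie algebra acts on the constants:
$$(D\varphi)(x_1,\dots,x_m)=D(\varphi(x_1,\dots,x_m))-\sum_i\varphi(\dots,Dx_i,\dots).$$
Using patterns, we see that
$$P^{[m]}\text{ is a finite sum of images of }\mathfrak g\text{-maps }\pi:A^{\otimes r}\to P^{[m]},\tag{2}$$
each given by inserting $r$ constants into a polynomial map. Precomposition gives $m$ commuting right actions of $E$ on $P^{[m]}$, compatible with $\mathfrak g$. Stability under $E_+$ always refers to all $m$ actions.

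**Lemma 2 (polarization).** *If $P^{[m]}$ is $(\mathfrak g,E_+)$-Noetherian, then $P$ is $\mathfrak g$-Noetherian.*

*Proof.* View $Y=(P^{[m]})^{\oplus d^m}$ as a space of multilinear maps $(A^d)^m\to P$. For a $\mathfrak g$-stable $R$-submodule $N\subseteq P_R$, put
$$N^\sharp=\{\varphi\in Y_R:\varphi(\mathfrak g,\dots,\mathfrak g)\subseteq N\}.$$
This is stable under $R$, $\mathfrak g$ and $E_+$.

For $u\in R\otimes A^{\otimes n}$, let $\partial^ju(\xi_1,\dots,\xi_j)$ be the image in $P_R$ of the coefficient of $t_1\cdots t_j$ in $u(z+\sum t_i\xi_i)$. Then $\partial^mu\in Y_R$, and
$$\partial^{j+1}u(\eta,\xi_1,\dots,\xi_j)=D_\eta\,\partial^ju(\xi_1,\dots,\xi_j)-\sum_i\partial^ju(\dots,D_\eta\xi_i,\dots).$$
So if the image $\bar u$ lies in $N$, then $\partial^mu\in N^\sharp$. The converse holds for $u$ homogeneous of degree $k\ge m$, because
$$\partial^mu(z,\dots,z)=k(k-1)\cdots(k-m+1)\,\bar u.$$
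Thus $N^\sharp$ determines $N$ in degrees at least $m$. The lower degrees of $P_R$ form a finite $R$-module. ∎

**Lemma 3 (coefficients).** *Let $T=F\oplus T_+$ be an affine commutative graded algebra on which $\mathfrak g$ acts by derivations. Let $M$ be a $T$-module with a compatible $\mathfrak g$-action and a set $\Omega$ of homogeneous $T$-linear operators. If $M/T_+M$ is $(\mathfrak g,\Omega)$-Noetherian, then $M$ is $(\mathfrak g,\Omega,T)$-Noetherian.*

*Proof.* Filter $M$ by the submodules $T_{\ge k}M$. This filtration is finite in each degree, so nested submodules with the same associated graded are equal. There is a surjection
$$(R\otimes T)\otimes(M/T_+M)\longrightarrow\operatorname{gr}M_R.$$
Elements of $\mathfrak g$ of positive degree raise degrees in $T$. On the associated graded they therefore act only through $M/T_+M$, as does $\Omega$. For a stable submodule $N$, the preimage of $\operatorname{gr}N$ is bigraded, so it is also stable under the Euler operator of $M/T_+M$. Apply the hypothesis with coefficient ring $R\otimes T$. ∎

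**Lemma 4 (reduction to trivial action).** *Let $\mathfrak g$ act by derivations on a commutative Noetherian algebra $C$. Let $X$ be a finite $C$-module with $m$ commuting $C$-linear actions of $E$, and with a $\mathfrak g$-action compatible with all of these. Call a $C$-submodule stable if it is preserved by $\mathfrak g$ and the $E$-actions. Suppose every stable subquotient killed by all copies of $E_+$ is $\mathfrak g$-Noetherian. Then $X$ is $(\mathfrak g,E_+)$-Noetherian.*

*Proof.* Write "good" for $(\mathfrak g,E_+)$-Noetherian. By Noetherian induction over $C$, we may assume that the quotient of $X$ by every nonzero stable submodule is good. It suffices to find one nonzero good stable submodule.

*Step 1: a prime action.* Take a nonzero stable $M\subseteq X$ and one of the $E$-actions. Its image $\bar E\subseteq\operatorname{End}_CM$ is affine, and is PI because $M$ is finite over $C$. By (P2), there is a $\mathfrak g$-stable prime $\mathfrak p$ of $\bar E$ maximal subject to $M_1=\operatorname{ann}_M\mathfrak p\ne0$. The submodule $M_1$ is stable. Put $E'=\bar E/\mathfrak p$.

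The module $M_1$ is torsion-free over the centre of $E'$. Indeed, its torsion submodule is stable, since $cu=0$ implies $c^2Du=0$. Being finite over $C$, it is killed by a single nonzero central element. If it were nonzero, some minimal prime over its annihilator would contradict the maximality of $\mathfrak p$.

If $E'_+=0$, replace $M$ by $M_1$ and pass to the next action. If this happens for all $m$ actions, the hypothesis gives a nonzero good stable submodule. So suppose $E'_+\ne0$.

*Step 2: adjoining traces.* Let $T$ be the trace algebra of $E'$ from (P3). Derivations commute with reduced trace, so $\mathfrak g$ acts on $T$. It is graded, and $T_0=F$ because $E'_0$ is finite-dimensional. Put
$$Z=\{c\in T_+:cT\subseteq E'\}.$$
This is a $\mathfrak g$-stable ideal of $T$ contained in $E'_+$. It is nonzero: intersect the ideal from (P3) with $E'_+$ and take a nonzero central element, which is a scalar multiple of its own trace.

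By torsion-freeness, $M'=ZM_1$ is a nonzero stable submodule on which $T$ acts, commuting with $C$ and all the $E$-actions. The stable submodules $T_+M'$ and $Z^kM'$ are nonzero. Hence $M'/T_+M'$ and $M'/Z^kM'$ are good.

By Lemma 3, $M'$ is $(\mathfrak g,E_+,T)$-Noetherian. The same lemma applies to the module $\bigoplus_k Z^kM't^k$ over the Rees algebra $\bigoplus_k Z^kt^k$, where $\deg t=0$, because the relevant quotient is again $M'/T_+M'$.

Let $N\subseteq M'_R$ be stable under $R,\mathfrak g,E_+,T$. It follows that $\bigoplus_k(N\cap Z^kM'_R)t^k$ is generated over the Rees algebra by finitely many of its $t$-components. Thus
$$N\cap Z^kM'_R\subseteq ZN\qquad\text{for large }k.\tag{3}$$

*Step 3: removing traces.* Let $(N_i)$ be an ascending chain in $M'_R$ stable under $R,\mathfrak g,E_+$. For large $i$, the module $TN_i=N$ is independent of $i$, and $ZN=ZN_i\subseteq N_i$. Fix $k$ as in (3). Then $N_i\cap Z^kM'_R=N\cap Z^kM'_R$ for large $i$. The images of the $N_i$ in $(M'/Z^kM')_R$ also stabilize. So $M'$ is good. ∎

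## 4. Trace operators

Fix $\alpha\ge0$. Call a set of variables *small* if it has $\alpha$ elements and *big* if it has $\alpha+1$. Let $I_\alpha(s,\mu)\subseteq A^{\otimes n}$ be spanned by the values of polynomial maps alternating in each of $s$ big and $\mu$ small disjoint sets. We suppress $n$ from the notation.

These subspaces are preserved by $\mathfrak g$ and by polynomial maps with constants. Moreover,
$$I_\alpha(0,\mu)=I_{\alpha-1}(\mu,0)\qquad(\alpha\ge1).\tag{4}$$
For fixed $n$, we have $I_\alpha(1,0)=0$ when $\alpha$ is large. Indeed, in each monomial many of the alternated variables lie in the same tensor factor and carry the same basis operator, so the Capelli identity applies.

For the rest of this section fix $\alpha\ge1$ and $s,\mu,n$. Put
$$P=A^{\otimes n}/I_\alpha(s+1,\mu),\qquad m=s+1,\qquad\mu'=\mu+2m.$$
Consider the finitely many patterns $g$ with $s$ big and $\mu'$ small distinguished sets. If $g$ has $r_g$ other variables, its alternation induces a $\mathfrak g$-map to $P$ from
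$$Q_g=\Big(\big(\textstyle\bigwedge^{\alpha+1}A\big)^{\otimes s}\otimes\big(\bigwedge^\alpha A\big)^{\otimes\mu'}\otimes A^{\otimes r_g}\Big)\Big/\ \text{image of }I_\alpha(s+1,\mu).$$
Put $Q=\bigoplus_gQ_g$. The resulting map $\psi:Q\to P$ has the same image as $I_\alpha(s,\mu')$. We call the factors $\bigwedge^\alpha A$ *small slots*.

An alternating map is a nonzero scalar multiple of its own alternation. Hence:

**(Z)** A polynomial map with constants into $Q$ that alternates in $m$ big and $\mu$ small sets is zero.

For $e\in E$, let $\delta(e)$ act on a small slot by
$$y_1\wedge\dots\wedge y_\alpha\longmapsto\sum_i y_1\wedge\dots\wedge ey_i\wedge\dots\wedge y_\alpha.$$
On the same slot, write
$$\chi_e(t)=\textstyle\bigwedge^\alpha(t-e)=\displaystyle\sum_{k=0}^\alpha \gamma_k(e)t^k.$$
This polynomial is monic. By Newton's formulas, its coefficients are polynomials in the $\delta(e^j)$.

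**Lemma 5.**

*(a) The operator $\delta(e)$ on $Q$ does not depend on the small slot. Consequently these operators generate a commutative unital algebra $C$, normalized by $\mathfrak g$.*

*(b) For $\varphi\in Q^{[m]}$, extended $C$-multilinearly, and $e_1,\dots,e_m\in E$,*
$$\varphi\big(\chi_{e_1}(e_1)x_1,\dots,\chi_{e_m}(e_m)x_m\big)=0.\tag{5}$$

*(c) The algebra $C$ is Noetherian, and $Q$ and $Q^{[m]}$ are finite $C$-modules.*

*Proof.* If a multilinear map $G(Y,x)$ alternates in $Y=(y_1,\dots,y_\alpha)$, then
$$\widehat G(Y,x)=G(Y,x)-\sum_iG(Y|_{y_i\to x},y_i)$$
alternates in $Y\cup\{x\}$.

(a) Write $[X|Y]$ for a pure tensor with entries $X,Y$ in two small slots. Apply (Z) to the additional big set $X\cup\{y_j\}$, and separately to $Y$ together with the entry $ex_i$. This gives
$$[X\mid y_j\to ey_j]=\sum_i[x_i\to y_j\mid y_j\to ex_i],$$
$$[x_i\to ex_i\mid Y]=\sum_j[x_i\to y_j\mid y_j\to ex_i].$$
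Summing over $j$ and $i$, respectively, proves independence of the slot. Operators on different slots commute. Finally, $[D,\delta(e)]=\delta([D,e])$.

(b) For $G$ as above, write $G((t-e)y_1,\dots,(t-e)y_\alpha,x)=\sum_kt^kG_k(Y,x)$. We claim that
$$\sum_kG_k(Y,e^kx)=\sum_k\widehat{G_k}(Y,e^kx).\tag{6}$$
Fix $i$. Write $\sum_kt^kJ_k(u)$ for the value of $G$ with $u$ in position $i$, with $(t-e)y_j$ in each position $j\ne i$, and with $y_i$ in the last position. The $i$th correction term in (6) is
$$\sum_k\big(J_{k-1}(e^kx)-J_k(e^{k+1}x)\big)=0,$$
which proves the claim.

We may assume $\varphi$ is a monomial. At least $\mu+m$ small slots contain none of the $x_i$. Treat their entries as variables, and compute $\chi_{e_i}$ on the $i$th of these slots, whose entries we call $Y_i$. Apply (6) to each pair $(Y_i,x_i)$. The left side of (5) becomes a sum of values of maps alternating in $m$ big and $\mu$ small sets, so it vanishes by (Z).

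(c) Let $C_0$ be generated by the $\gamma_k(L_v)$, where $v$ runs through the finite set of words in (P1). Consider a pattern for $Q$ or $Q^{[m]}$ with homogeneous constants of large total degree. One constant has large degree, so it is a combination of words containing some $v^{m(\alpha+1)}$. By (5), replacing this subword by $(\chi_{L_v}(v)v)^m$ gives zero. Our element is therefore a $C_0$-combination of elements of smaller degree.

Thus $Q$ and $Q^{[m]}$ are finite over $C_0$. So is $C\subseteq\operatorname{End}_{C_0}Q$. ∎

A *point* is a unital $F$-algebra map $\theta:C\to K$ to an algebraically closed field. Let $\mathfrak a_\theta\subseteq A_K=K\otimes A$ be the $\mathcal H'$-ideal generated by all $\chi_e^\theta(e)a$, where $\chi^\theta_e=\theta(\chi_e)$. By (P1), $A_K/\mathfrak a_\theta$ is finite-dimensional. Let $B_\theta$ be its quotient by its largest nilpotent $\mathcal H'$-ideal.

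**Lemma 6.** *We have $\dim_KB_\theta\le\alpha$. If equality holds, then $\chi_e^\theta$ is the characteristic polynomial of $e$ on $B_\theta$ for all $e\in E$, and $\theta(\gamma_0(e))\ne0$ for some $e\in E_+$.*

*Proof.* By Lemma 1, $B_\theta$ is a product of $\mathcal H'$-simple algebras $B_i$. These are pairwise nonisomorphic simple $K\otimes E$-modules on which $E_+$ acts nontrivially. By density, $K\otimes E_+$ maps onto $\prod_i\operatorname{End}_KB_i$.

A generic element of a sufficiently large finite-dimensional subspace of $E$, or of $E_+$, therefore has $\dim B_\theta$ distinct nonzero eigenvalues. It is annihilated by the monic polynomial $\chi_e^\theta$ of degree $\alpha$. All assertions follow, since $\chi_e^\theta$ depends polynomially on $e$. ∎

**Lemma 7.** *Let $\mathfrak c\subseteq C$ be an ideal such that $\dim B_\theta<\alpha$ for every point with $\theta(\mathfrak c)=0$. Let $X$ be $Q$ or $Q^{[m]}$, and let $\pi:A^{\otimes r}\to X$ insert constants into a polynomial map. Then $\pi(I_\alpha(0,\nu))\subseteq\mathfrak cX$ for large $\nu$.*

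*Proof.* Put $\bar X=X/\mathfrak cX$. By primary decomposition, $\bar X$ embeds in a finite sum of modules $\bar X_{\mathfrak p}/\mathfrak p^l\bar X_{\mathfrak p}$ with $\mathfrak p\supseteq\mathfrak c$. It suffices to treat one of them.

Choose a coefficient field of $C_{\mathfrak p}/\mathfrak p^lC_{\mathfrak p}$ containing $F$, and extend scalars from it to its algebraic closure $K$. We obtain a point $\theta$ with $\theta(\mathfrak c)=0$, and a $K\otimes C$-module $X'$ killed by $\mathfrak m^l$, where $\mathfrak m=\ker(K\otimes C\to K)$. Extend $\pi$ to $\pi':A_K^{\otimes r}\to X'$.

The ideal $\mathfrak a_\theta$ is spanned by elements $e'\chi^\theta_e(e)a$ with $e,e'\in E$. Each differs from $e'\chi_e(e)a$ by an element of $\mathfrak m\otimes A$. Expand a product of $m+l$ such elements. Each term has either $m$ factors of the form $e'\chi_e(e)a$, or $l$ factors in $\mathfrak m\otimes A$. By (5), $\pi'$ therefore kills every pure tensor with a factor in $\mathfrak a_\theta^{m+l}$.

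The ideal $\mathfrak b=\ker(A_K\to B_\theta)$ has codimension less than $\alpha$, and $\mathfrak b^q\subseteq\mathfrak a_\theta^{m+l}$ for some $q$. Evaluate a polynomial map with $\nu$ alternating small sets on a basis of $A_K$ extending a basis of $\mathfrak b$. In a nonzero evaluation, each set contains an element of $\mathfrak b$. If $\nu>rq$, every resulting monomial has a tensor factor in $\mathfrak b^q$, so $\pi'$ kills it. ∎

## 5. Proof of Theorem A

**Proposition 8.** *Every $A^{\otimes n}$ is $\mathfrak g$-Noetherian.*

*Proof.* We prove by lexicographic induction on $(\alpha,s)$ that $A^{\otimes n}/I_\alpha(s,\mu)$ is $\mathfrak g$-Noetherian for all $n,\mu$. This suffices, since $I_\alpha(1,0)=0$ for large $\alpha$.

For $\alpha=0$ the quotient is finite-dimensional. For $\alpha\ge1$ and $s=0$, use (4).

To pass from $s$ to $s+1$, use the notation of §4. The module $P/\psi(Q)$ is a quotient of $A^{\otimes n}/I_\alpha(s,\mu')$, so it is $\mathfrak g$-Noetherian by induction. It remains to treat $Q$. By Lemmas 2, 4 and 5, it suffices to treat a stable subquotient $M/M'$ of $X=Q^{[m]}$ killed by all copies of $E_+$.

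Let $\mathfrak d\subseteq C$ be generated by the $\gamma_0(e)$, $e\in E_+$. It is $\mathfrak g$-stable, because $[D,\gamma_0(e)]$ is the coefficient of $t$ in $\gamma_0(e+t[D,e])$. Identity (5) shows that $\mathfrak d^mM\subseteq M'$. By the Artin–Rees lemma, $M\cap\mathfrak d^kX\subseteq M'$ for some $k$. Thus $M/M'$ is a $\mathfrak g$-subquotient of $X/\mathfrak d^kX$.

By Lemma 6, the ideal $\mathfrak d^k$ satisfies the hypothesis of Lemma 7. By (2), $X/\mathfrak d^kX$ is therefore a quotient of a finite sum of modules $A^{\otimes r}/I_\alpha(0,\nu)$. These are $\mathfrak g$-Noetherian by induction. ∎

For every T-space $\Gamma$, the subspace $\Gamma(A)$ is $\mathfrak g$-stable. By (1) and Proposition 8, T-spaces satisfy ACC in every variety $\mathcal V$ considered in §2. This includes the variety generated by $W$.

It also includes the variety defined by associativity, one ordinary identity of $W$, and the multilinear identities of $W$ of degree at most two. This variety is finitely based, because $\mathcal H$ is finite-dimensional. The identities of $W$ are finitely generated modulo its identities, by ACC. This proves Theorem A. ∎

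## 6. Trace forms

The ordinary trace form of an $H$-simple algebra can be degenerate. The following result, combined with (P5), replaces its nondegeneracy.

**Proposition 9.** *Let $B$ be a finite-dimensional $H$-module algebra over an algebraically closed field $K$ of characteristic zero, without nonzero nilpotent $H$-ideals. Put*
$$N=\{a\in B:\operatorname{tr}_B(L_ah)=0\text{ for all }h\in H\}.$$
*If subspaces $U,U'$ satisfy $UU'\subseteq N$, then $\dim U+\dim U'\le\dim B$.*

*Proof.* We use Sweedler notation without summation signs. The letter $\mathsf C$ denotes a finite-dimensional subcoalgebra of $H$. These subcoalgebras exhaust $H$.

*Step 1: we may assume that $H$, $S(H)$ and $S^2(H)$ have the same image $\bar H$ in $\operatorname{End}B$.* The images of the Hopf subalgebras $S^j(H)$ stabilize. By (P4), it suffices to show that an $H$-simple $B$ is $S(H)$-simple. We can then replace $H$ by some $S^j(H)$, which only enlarges $N$.

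Make $M=\operatorname{Hom}(\mathsf C,B)$ a bimodule by $(a\varphi b)(h)=(h_1a)\varphi(h_2)b$. The common annihilator of these bimodules consists of the elements $\sum a_i\otimes b_i$ with $\sum(ha_i)cb_i=0$ for all $h\in H$ and $c\in B$. It is an ideal of $B\otimes B^{op}$ stable under $H\otimes1$. By Burnside's theorem, $H$ and the multiplications generate $\operatorname{End}B$, so this ideal has the form $B\otimes J$. Considering $1\otimes b$ gives $J=0$.

Thus $M$ is faithful for large $\mathsf C$. Since $B\otimes B^{op}$ is self-injective, the free bimodule $B\otimes B$ is a direct summand of a finite sum of copies of $M$.

The bijection $(\tau\varphi)(h)=S(h_1)\varphi(h_2)$ satisfies
$$\tau(a\varphi b)(h)=a\,(\tau\varphi)(h_2)\,(S(h_1)b).$$
For an $S(H)$-stable ideal $I$, this gives $\tau(MI)\subseteq\operatorname{Hom}(\mathsf C,I)=\tau(IM)$. Hence $MI\subseteq IM$, and so $B\otimes I\subseteq I\otimes B$. Therefore $I=0$ or $I=B$.

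*Step 2: symmetry.* We have
$$hL_a=L_{h_1a}h_2,\qquad L_aS(h)=S(h_1)L_{h_2a},\qquad L_{ha}=h_1L_aS(h_2).$$
The last formula shows that $N$ is $H$-stable. If $U$ is $H$-stable, the first two give $\bar HL_U=L_U\bar H$. Cyclicity of trace then gives
$$\{b:Ub\subseteq N\}=\{b:bU\subseteq N\},\tag{7}$$
and this subspace is $H$-stable by the last formula.

*Step 3: optimal pairs.* Call $(U,U')$ *optimal* if $UU'\subseteq N$ and $\dim U+\dim U'$ has the largest possible value $\sigma$. If $(U_1,U_1')$ and $(U_2,U_2')$ are optimal, then by counting dimensions so are
$$(U_1+U_2,\ U_1'\cap U_2')\quad\text{and}\quad(U_1\cap U_2,\ U_1'+U_2').$$
Hence among optimal pairs there is a largest first component $U_{\max}$ and a largest second component $U'_{\max}$.

For a unit $u$, the pair $(Uu,u^{-1}U')$ is optimal whenever $(U,U')$ is. Units span $B$. So $U_{\max}$ is a right ideal and $U'_{\max}$ is a left ideal.

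*Step 4: both are $H$-stable.* Put $\mathsf D=\mathsf C^*$. Define an algebra map
$$\rho:B\to B\otimes\mathsf D=\operatorname{Hom}(\mathsf C,B),\qquad\rho(b)(h)=S^2(h)b.$$
The maps $b\otimes\lambda\mapsto\rho(b)\lambda$ and $b\otimes\lambda\mapsto\lambda\rho(b)$ are bijective. Their inverses send $\varphi$ to $h\mapsto S^3(h_1)\varphi(h_2)$ and to $h\mapsto S(h_2)\varphi(h_1)$, respectively.

Embed $\mathsf D$ unitally in a matrix algebra $M_n(K)$, and tensor these bijections over $\mathsf D$ with the column and row modules. With $v_i$ the standard columns, we obtain bijections of $B^n$:
$$(b_i)\mapsto\sum_i\rho(b_i)v_i,\qquad(a_i)\mapsto\sum_iv_i^t\rho(a_i).$$
For an optimal pair $(U,U')$, let $\mathbf U'$ be the image of $(U')^n$ under the first map and $\mathbf U$ the image of $U^n$ under the second. Their dimensions sum to $n\sigma$. Since $\rho(N)\subseteq M_n(N)$, we have $\sum_ia_ib_i\in N$ for all $a\in\mathbf U$ and $b\in\mathbf U'$. Put
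$$U_i=\{a_i:a\in\mathbf U,\ a_j=0\text{ for }j<i\},\qquad U_i'=\{b_i:b\in\mathbf U',\ b_j=0\text{ for }j>i\}.$$
Then $U_iU_i'\subseteq N$, and the dimensions of all these spaces sum to $n\sigma$. So every pair $(U_i,U_i')$ is optimal.

In particular, the first coordinates of $\mathbf U$ lie in $U_{\max}$, and the last coordinates of $\mathbf U'$ lie in $U'_{\max}$. Reordering gives the same conclusion for every coordinate. The entries of $\rho(a)$ span $S^2(\mathsf C)a$. Hence $HU\subseteq U_{\max}$ and $HU'\subseteq U'_{\max}$, as required.

*Step 5.* By (7), an optimal pair with an $H$-stable component can be reversed. Hence $U_{\max}=U'_{\max}$, and this is an $H$-ideal $U$. Its optimal partner $U'$ is the subspace (7), which is also an $H$-ideal. Every $a\in U\cap U'$ has $\operatorname{tr}(L_a^j)=0$ for all $j\ge2$, and so is nilpotent. Thus $U\cap U'$ is a nilpotent $H$-ideal, hence zero. Therefore $\sigma\le\dim B$. ∎

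## 7. Proof of Theorem B

Construct $A$ from the variety generated by $W$, so that $c_n(W)=\dim O(n)$. Choose $(\alpha,s)$ lexicographically minimal such that $I_\alpha(s+1,\mu)=0$ in $A$ for some $\mu$. By (1), $A$ is not nilpotent, so $\alpha\ge1$. Minimality and (4) give
$$I_\alpha(s,\nu)\ne0\text{ in }A\text{ for every }\nu.\tag{8}$$

### Upper bound

By (1), $c_n(W)$ is at most the $n$th $\mathcal H'$-codimension of $A$. The diagrams in the cocharacter of $A$ have height at most some $k$, by the Capelli identity. They also satisfy $\lambda_{\alpha+1}\le s+\mu$. So they have a bounded number $b$ of boxes below row $\alpha$, and the corresponding irreducibles have dimension at most $n^b\alpha^n$.

The sum of their multiplicities is at most the dimension of the degree $n$ part of the relatively free algebra of rank $k$. This is polynomially bounded by (P1), which proves the upper bound.

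### Lower bound

Apply §4 with $P=A$. Put
$$\mathfrak c_g=\{c\in C:\psi(cQ_g)=0\},\qquad\mathfrak c=\bigcap_g\mathfrak c_g.$$
These are ideals of $C$.

We claim that some point $\theta$ has $\theta(\mathfrak c)=0$ and $\dim B_\theta=\alpha$. Take a polynomial map with $s$ big and $\mu'+\nu$ small alternating sets. Expand it in the patterns of §4, and then alternate in the last $\nu$ sets. Its values lie in $\sum_g\psi\pi_g(I_\alpha(0,\nu))$, where $\pi_g$ is the quotient map from a tensor power of $A$ onto $Q_g$. If the claim failed, Lemma 7 would make these values zero for large $\nu$, contradicting (8).

Fix such a $\theta$. Its kernel is prime, so it contains some $\mathfrak c_g$. By Lemma 6, $\theta(\delta(e))=\operatorname{tr}_{B_\theta}(e)$.

Choose $a_1,\dots,a_\alpha\in A$, each even or odd, that map to a basis of $B_\theta$. Say $\alpha_0$ are even and $\alpha_1$ are odd. Since $B_\theta$ is unital, we may assume $\operatorname{tr}L_{a_1}\ne0$.

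By Lemma 1, Proposition 9 and (P5), there are $k\ge1$ and $h_{pq}\in H'$ for which
$$\Theta=\det\big(\delta(L_{x_{pi}}L_{y_{qj}}h_{pq})\big)_{(p,i),(q,j)},\qquad 1\le p,q\le k,\quad1\le i,j\le\alpha,$$
has nonzero image under $\theta$ at $x_{pi}=a_i$, $y_{qj}=a_j$. Zariski density allows the $h_{pq}$ to be chosen over $F$. The expression $\Theta$ is multilinear, alternates in $2k$ small sets, and has no other variables. Denote its value at this substitution by $\Theta(a)$.

For all $j\ge1$ and $0\le i<2k\alpha$, the element $c=\Theta(a)^j\delta(L_{a_1})^i$ lies outside $\mathfrak c_g$. So $\psi(cu)\ne0$ for some pure tensor $u\in Q_g$ whose entries are even or odd. The number $n_0$ of these entries is fixed.

Put $M=2kj$. We have obtained a polynomial map $A^n\to A$ with
$$n=M\alpha+i+n_0.$$
It alternates in $M$ small sets and has a nonzero value in which each set is evaluated at $(a_1,\dots,a_\alpha)$. Every large $n$ occurs, and $n-M\alpha$ is bounded.

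On arguments with these parities, our map equals $f^\pm$ for some $f\in O(n)$. By averaging, we may take $f$ alternating in the even variables and symmetric in the odd variables of each of the $M$ sets. The signed evaluation is symmetric in the $M$ variables of these sets assigned to each even $a_l$, and alternating in those assigned to each odd $a_l$.

Since the evaluation is nonzero on $f$, Young's rule shows that the restriction of $O(n)$ to $\mathfrak S_{M\alpha_0}\times\mathfrak S_{M\alpha_1}$ contains the irreducible indexed by the rectangles $(M^{\alpha_0})$ and $(\alpha_1^M)$. By branching, some constituent of $O(n)$ has a diagram containing both rectangles. For large $M$, the hook formula for their union gives
$$c_n(W)\ge\frac{(M\alpha-\alpha_0\alpha_1)!}{((M+\alpha)!)^\alpha\,(2M)^{\alpha_0\alpha_1}}.$$
By Stirling's formula this is at least $n^{-r}\alpha^n$ for a fixed $r$ and all large $n$. This proves Theorem B. A nilpotent algebra has exponent zero, so the conjecture follows as well. ∎

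## 8. Proof of Theorem C

Let $H$ be finite-dimensional and not semisimple, over any field $F$ of characteristic zero. Let $\Lambda\ne0$ be a right integral, and put $H^+=\ker\varepsilon$. By [Mo, Ch. 2],
$$\Lambda H^+=0,\qquad H\Lambda=F\Lambda,\qquad\Lambda\in H^+.$$
The last property is equivalent to non-semisimplicity.

Let $\mathcal F$ be the free nonunital $H$-module algebra on one generator $z$, that is, the tensor algebra of $Hz=Fz\oplus H^+z$. Let $\mathfrak n$ be the ideal generated by $H^+z$. It is stable under $H$ and all endomorphisms. On $\mathfrak n^k/\mathfrak n^{k+1}$, the Hopf algebra acts only on the $k$ letters from $H^+z$. In particular, $\Lambda\mathfrak n\subseteq\mathfrak n^2$.

Put $y=\Lambda z$. Identify a subspace $Y\subseteq\mathfrak n^3/\mathfrak n^4$ with $F[t_0,t_1,t_2,t_3]$ by
$$z^{i_0}yz^{i_1}yz^{i_2}yz^{i_3}\longleftrightarrow t_0^{i_0}t_1^{i_1}t_2^{i_2}t_3^{i_3}.$$
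Define $\Phi:Y\to F[v]$ by formal integration:
$$\Phi(f)=\int_0^v f(0,t,t,v)\,t(v-t)\,dt.$$

**Lemma 10.** *The subspace $\ker\Phi$ is an $H$-ideal of $\mathcal F/\mathfrak n^4$ stable under all endomorphisms.*

*Proof.* The Hopf algebra acts on $Y$ by scalars, and multiplication by $\mathfrak n$ kills $Y$. Also $\Phi(zf)=0$ and $\Phi(fz)=v\Phi(f)$. So $\ker\Phi$ is an $H$-ideal.

An endomorphism sends $z$ to $p(z)+u$, where $p(0)=0$ and $u\in\mathfrak n$. Modulo $\mathfrak n^2$ we have $\Lambda u=0$ and $\Lambda(z^k)=\sum_{i+j=k-1}z^iyz^j$. The endomorphism therefore sends $f\in Y$ to
$$f^p=f\big(p(t_0),\dots,p(t_3)\big)\prod_{i=1}^3\frac{p(t_i)-p(t_{i-1})}{t_i-t_{i-1}}.$$
Change of variables gives
$$\Phi(f^p)=\int_0^v f\big(0,p(t),p(t),p(v)\big)\,p(t)\big(p(v)-p(t)\big)p'(t)\,dt=\Phi(f)(p(v)).$$
Hence $\ker\Phi$ is preserved. ∎

Let $W=(\mathcal F/\mathfrak n^4)/\ker\Phi$. It is affine and relatively free of rank one. It is PI because $\mathcal F/\mathfrak n$ is commutative. Since
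$$\Phi(t_1^bt_3^c)=\frac{v^{b+c+3}}{(b+2)(b+3)},$$
we have in $W$, for all $b,c\ge0$,
$$(b+2)(b+3)\,yz^by^2z^c=6\,y^3z^{b+c}\ne0.\tag{9}$$

These relations cannot hold in an algebra finite-dimensional over an extension field. To see this, pass to the algebraic closure. For large $n$ we then have $z^n=w(n)$, where
$$w(n)=\sum_{\lambda\ne0}\lambda^nw_\lambda(n)$$
is a finite sum and the $w_\lambda$ are polynomials with coefficients in the algebra. An exponential polynomial that vanishes at all large integers vanishes at every integer. So for each large $c$, the equality
$$(b+2)(b+3)\,y\,w(b)\,y^2\,w(c)=6\,y^3w(b+c)$$
holds for all $b\in\mathbb Z$. Taking $b=-2$ gives $y^3z^{c-2}=0$ for large $c$, contradicting (9).

Finally, suppose $W$ has the identities of the Grassmann envelope of a finite-dimensional $H$-module superalgebra $B$ over a field $K\supseteq F$. The purely even case covers ordinary finite-dimensional algebras. Being relatively free of rank one, $W$ is isomorphic to the $H$-subalgebra over $F$ generated by the generic element
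$$\sum_i b_i\otimes s_i+\sum_jb_j'\otimes\eta_j\ \in\ B\otimes_KK(s_i)\otimes_K\textstyle\bigwedge(\eta_j),$$
where the $b_i$ and $b_j'$ are bases of the even and odd parts of $B$. The ambient algebra is finite-dimensional over $K(s_i)$, a contradiction. This proves Theorem C. ∎

**Remark (the antipode is needed in Theorem A).** Let $W\subseteq M_3(F[t])$ be generated by $V=\langle e_{12},e_{23},te_{22}\rangle$. Grade it by the multiplicative monoid $\{1,s,0\}$ with $s^2=0$, putting $W_s=V$ and $W_0=W^2$. Then $W$ is a PI module algebra over a three-dimensional bialgebra. For $n\ge1$ and variables of degree $s$, the values of $[x_1,x_2]y^n[x_3,x_4]$ span the graded ideal $Ft^{n+2}e_{13}$. None of these polynomials follows from the others modulo the identities of $W$, so ACC on T-ideals fails.
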